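\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\title[Tangent cones along non-isolated singularities]{Tangent cones along non-isolated singularities: a density estimate at cylindrical cones, and uniqueness for area-minimizing hypersurfaces outside a set of codimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
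We prove that an $n$-dimensional area-minimizing hypersurface in a smooth Riemannian manifold has a unique tangent cone at every point outside a set of Hausdorff dimension at most $n-8$. Outside that set, the singular set is covered by countably many $C^1$ submanifolds of dimension $n-7$. The same holds for stable minimal hypersurfaces. No integrability, strict stability or strict minimality of the cones is assumed, and the singular set may have arbitrary gaps.

We also obtain a result on every stratum $\mathcal S^k$ of a stationary integral varifold of arbitrary codimension. At $\cH^k$-a.e.\ point of $\mathcal S^k$, if one tangent cone is $C\times\R^k$, where $C$ has multiplicity one and a smooth link, then it is the only tangent cone.

Both results follow from a local theorem near a cylindrical cone. At each scale, the points at which the density excess fails to drop lie close to a $(k-1)$-dimensional plane. Counting scales then shows that the excess decays outside a set of small $s$-dimensional content, for any $s>k-1$.
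\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the tangent cones of a minimal submanifold at singular points that need not be isolated. The principal case is that of an $n$-dimensional area-minimizing hypersurface, but the estimates apply to stationary integral varifolds in any codimension.

For area-minimizing currents of codimension at least two, the singular set has dimension at most $n-2$ (\cite{Alm}). Krummel and Wickramasekera (\cite{KW}), and independently De~Lellis, Minter and Skorobogatova (\cite{DMS}), proved that the tangent cone is unique at $\cH^{n-2}$-a.e.\ point. The cones in their theorem are sums of planes.

In codimension one that theorem gives no information, since the singular set has dimension at most $n-7$ (\cite{Fed70}). The relevant cones are now cylinders $C\times\R^{n-7}$ over seven-dimensional minimizing cones $C$. These have not been classified, and their Jacobi fields are not known to be integrable. When $n=7$, uniqueness is a theorem of Simon (\cite{Sim83}). When $n\ge8$, it is known at every point only for particular cones, while the general structure theorems (\cite{Sim95}, \cite{NV}) discard an $\cH^{n-7}$-null set. Such a set can have dimension $n-7$, and it can be the whole singular set. Indeed, in a smooth metric, any closed subset of $\R^{n-7}$ is the singular set of a stable minimal hypersurface (\cite{Sim23}). We show that uniqueness can fail only on a set whose dimension is at most $n-8$.

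We embed the ambient manifold isometrically in $\R^D$ and write $V_{X,r}$ for the image of a varifold $V$ under $Y\mapsto(Y-X)/r$. Varifolds are compared by
\[
\dd(V,V')=\sup\Big\{\Big|\int\varphi\,d\|V\|-\int\varphi\,d\|V'\|\Big| : \varphi\in C^1_c(\B_3),\ |\nabla\varphi|\le1\Big\}.
\]
We say that $V$ \emph{converges logarithmically} at $X$ if there are a cone $\bC_X$ and constants $C,\alpha>0$ such that
\begin{equation}\label{rate}
\dd(V_{X,r},\bC_X)\le C|\log r|^{-\alpha}\qquad\text{for all small }r>0 .
\end{equation}
In that case $\bC_X$ is the only tangent cone to $V$ at $X$.

The spine $S(\bC)$ of a cone $\bC$ is the largest subspace along which $\bC$ is translation invariant. The stratum $\mathcal S^k=\mathcal S^k(V)$ is the set of points of $\spt\|V\|$ at which every tangent cone has spine of dimension at most $k$. For $1\le k\le n-1$, a \emph{regular $k$-cylinder} is a stationary cone $q\,|C\times L|$, where $q$ is a positive integer, $L$ is a $k$-dimensional subspace, and $C\subset L^\perp$ is a non-planar cone whose link is a compact, smooth, embedded submanifold.

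By a \emph{stable hypersurface} we mean a stationary integral $n$-varifold $V$ in a smooth Riemannian $(n+1)$-manifold whose regular part is stable and which satisfies $\cH^{n-1}(\sing V)=0$. Every area-minimizing rectifiable current of codimension one is an example, away from its boundary.

\begin{theorem}[Corollary~\ref{cor-hyp}]\label{main1}
Let $n\ge 8$ and let $V$ be an $n$-dimensional area-minimizing hypersurface, or more generally a stable hypersurface. Then $\sing V=\mathcal S\cup\mathcal Z$, where:
\begin{itemize}
\item[(a)] $\dim_{\cH}\mathcal Z\le n-8$;
\item[(b)] at every $X\in\mathcal S$ the tangent cone is unique, it is a regular $(n-7)$-cylinder, and \eqref{rate} holds;
\item[(c)] $\mathcal S$ is contained in a countable union of $(n-7)$-dimensional $C^1$ submanifolds.
\end{itemize}
\end{theorem}

In $\R^9$, for instance, the points with more than one tangent cone form a set of dimension zero. The theorem is local, so it also covers hypersurfaces of finite Morse index, which are stable near all but finitely many points.

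The second result requires neither stability nor any restriction on the codimension. It extends Simon's theorem on isolated singularities to almost every point of each higher stratum.

\begin{theorem}[Theorem~\ref{global}(b)]\label{main2}
Let $V$ be a stationary integral $n$-varifold in a smooth Riemannian manifold and let $1\le k\le n-1$. For $\cH^k$-a.e.\ $X\in\mathcal S^k$, if at least one tangent cone at $X$ is a regular $k$-cylinder of multiplicity one, then it is the unique tangent cone at $X$ and \eqref{rate} holds.
\end{theorem}

Both theorems are deduced from a local statement, whose simplest form is the following.

\begin{theorem}[Theorem~\ref{local}]\label{main3}
Let $\bC$ be a regular $k$-cylinder of multiplicity one, let $s\in(k-1,k]$ and let $\eta>0$. There is $\eps>0$ such that, if $V$ is a stationary integral varifold in $\B_3$ with $\dd(V,\bC)\le\eps$, then
\[
\{X\in\B_1:\Theta(V,X)\ge\Theta(\bC,0)\}=G\cup Z,
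\]
where $V$ converges logarithmically at every point of $G$, and $Z$ is covered by balls whose radii satisfy $\sum_j\rho_j^{\,s}\le\eta$.
\end{theorem}

The proof rests on an estimate (Theorem~\ref{loj}) that bounds a power $\beta<2$ of the density excess by the failure of $V$ to be invariant under dilations and under translations along a $k$-plane. The monotonicity formula at any $k+1$ independent points controls both failures. It follows that the excess cannot remain nearly constant, from one scale to the next, at $k+1$ independent points. So at each scale a given point either loses a definite part of its excess or lies in a thin tube around a $(k-1)$-plane. The points for which the second alternative occurs at almost all scales can be covered by few balls. At every other point the excess decays fast enough for the rescalings to converge, because monotonicity prevents it from growing in the meantime.

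We do not prove uniqueness at every point, and our estimate does not apply to cross-sections with singular links. We know of no example in which the exceptional set for uniqueness is non-empty.

The paper is organized as follows. Section~\ref{compare} describes the relation to earlier work. Section~\ref{estimate} proves the density estimate, and Section~\ref{decay} proves the local theorem. In Section~\ref{unique} we deduce Theorems~\ref{main1} and~\ref{main2}, together with a corresponding result for multiplicity one classes such as Lipschitz minimal graphs.

\section{The work of Simon and of Naber and Valtorta: a brief comparison}\label{compare}

A multiplicity one tangent cone with smooth link is unique. This was shown by Allard and Almgren (\cite{AA}) under an integrability hypothesis, and by Simon (\cite{Sim83}) in general. We use the \L ojasiewicz inequality of \cite{Sim83} as stated there. The examples of Adams and Simon (\cite{AS}), multiplied by $\R^k$, show that the logarithm in Theorems~\ref{main2} and~\ref{main3} cannot in general be replaced by a power of $r$.

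For cylinders $C\times\R$ over particular cones, uniqueness at every point is due to Simon (\cite{Sim94}), Sz\'ekelyhidi (\cite{Sze}) and Firester, Tsiamis and Wang (\cite{FTW}). Together these works cover the minimizing quadratic cones; see \cite{HS} for a recent account. Li (\cite{Li}) treats special Lagrangian cones with immersed links. These results use detailed information about the cone, and they are not contained in ours.

Theorem~\ref{main3} has the same shape as \cite[Theorem~1]{Sim93} and as the decomposition theorem in the last section of \cite{KW}. In those results the cross-sections are integrable, the decay requires that the points of high density have no large gaps, and the remainder is covered by balls whose $k$-dimensional content is smaller than the original by a fixed factor. Iteration then leaves an $\cH^k$-null set. Here there is no integrability or gap hypothesis, and the remainder has small $s$-dimensional content for any $s>k-1$.

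The closest earlier work is \cite{Sim95}. There Simon applies the \L ojasiewicz inequality to the slices of a nearly cylindrical submanifold, and averages the monotonicity formula over a measure on the singular set, to prove rectifiability in multiplicity one classes. The slicing in Section~\ref{estimate} is his idea. The vector field in Lemma~\ref{move} is of the kind used in \cite[Lemma~3.4]{Sim93} and in \cite{KW}. We claim no novelty for the almost everywhere statement of Theorem~\ref{main2} in the special case of the top stratum of a multiplicity one class, which is the setting of \cite{Sim95}.

Naber and Valtorta (\cite{NV}) proved that every stratum $\mathcal S^k$ of an integral varifold with bounded mean curvature is countably $k$-rectifiable, and that the spine of the tangent cone is unique at $\cH^k$-a.e.\ point of $\mathcal S^k$. Their theorem does not determine the cross-section. We use their rectifiability theorem for Theorem~\ref{main2}, but not for Theorems~\ref{main1} and~\ref{main3}. Obtaining translation invariance from monotonicity at independent points, and covering points according to their behaviour at each scale, are techniques of \cite{CN} and \cite{NV}. The additional step in Section~\ref{decay} is to run such a covering with a decreasing sequence of density thresholds dictated by the \L ojasiewicz exponent.

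\section{Bounding the density excess by the failure of invariance under dilations and translations}\label{estimate}

\subsection{Notation and preliminaries}

We write $\B_r(X)$ for an open ball in $\R^D$ and put $\B_r=\B_r(0)$. In an integral with respect to $\|V\|$, the symbol $\perp$ denotes projection onto the normal space of $V$.

We consider pairs $(V,\kappa)$, where $V$ is an integral $n$-varifold in $\B_3$ whose generalized mean curvature has the form $H(Y)=h(Y,T_YV)$ for a smooth function $h$ with $\|h\|_{C^1}\le\kappa$. Thus
\begin{equation}\label{fv}
\int\dv_V\xi\,d\|V\|=-\int H\cdot\xi\,d\|V\|\qquad\text{for all }\xi\in C^1_c(\B_3;\R^D).
\end{equation}
A \emph{class} is a set $\cV$ of such pairs with the property that $(V_{X,r},\kappa r)\in\cV$ whenever $(V,\kappa)\in\cV$, $X\in\B_1$ and $0<r\le1/2$.

The pairs $(V,0)$ with $V$ stationary form a class. Suppose instead that $V$ is stationary in a smooth submanifold $N\subset\R^D$, and let $U$ be a small ball centred on $N$. Then $H(Y)$ is the trace over $T_YV$ of the second fundamental form of $N$. For a suitable $K\ge1$, the pairs $(V_{X,r},Kr)$ with $\B_{3r}(X)\subset U$ therefore form a class, which we call the \emph{class of $V$}.

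We use the following standard facts (\cite{All}, \cite{SimGMT}, \cite{Whi}). If $\kappa_i\to0$ and $\dd(V_i,\bC)\to0$ for a stationary integral cone $\bC$, then $V_i\to\bC$ as varifolds in $\B_3$. The density is upper semicontinuous under this convergence. The spine satisfies $S(\bC)=\{Y:\Theta(\bC,Y)\ge\Theta(\bC,0)\}$, and the spine of a regular cylinder $q|C\times L|$ is $L$. Finally, $\dim_{\cH}\mathcal S^k\le k$.

\medskip
\noindent\textbf{Hypothesis $(\star)$.} $\bC=q|C\times L_0|$ is a regular $k$-cylinder and $\cV$ is a class with the following property. If $(V_i,\kappa_i)\in\cV$, $\kappa_i\to0$ and $\dd(V_i,\bC)\to0$, then on each compact subset of $\B_3\setminus L_0$, for large $i$, the varifold $V_i$ is the sum of $q$ graphs of smooth normal sections over $C\times L_0$, and these sections tend to zero in $C^{2,1/2}$.

\begin{lemma}\label{hyp}
Hypothesis $(\star)$ holds if $q=1$, or if $\cV$ is the class of a stable hypersurface.
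\end{lemma}

\begin{proof}
If $q=1$, apply Allard's regularity theorem and the Schauder estimates. In the second case the rescaled ambient manifolds converge to an $(n+1)$-plane containing $\spt\|\bC\|$. By the sheeting theorem (\cite{SS}, \cite{Wic}), near each point of $\spt\|\bC\|\setminus L_0$ the varifold $V_i$ consists of $q$ ordered smooth graphs converging smoothly. The link of $C$ is a compact embedded hypersurface of a sphere, so it is two-sided. The local sheets therefore fit together, in order, into $q$ graphs.
\end{proof}

Under Hypothesis $(\star)$ we put $d=n-k$ and $\Theta_0=\Theta(\bC,0)$. We write $\Sigma$ for the link of $C$ and $|\Sigma|$ for its $(d-1)$-dimensional measure. By \cite[Theorem~3]{Sim83}, there are $\lambda\in(0,1/2)$ and $C_\Sigma<\infty$ such that
\begin{equation}\label{LS}
\big||\Sigma'|-|\Sigma|\big|^{1-\lambda}\le C_\Sigma\sup|H_{\Sigma'}|
\end{equation}
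for every submanifold $\Sigma'$ of the unit sphere of $L_0^\perp$ which is a normal graph over $\Sigma$ with sufficiently small $C^{2,1/2}$ norm. Here $H_{\Sigma'}$ is the mean curvature of $\Sigma'$ in the sphere. If $d=1$, then $\Sigma$ is a finite set and \eqref{LS} is trivial. We set
\[
\beta=2(1-\lambda)\in(1,2).
\]

Fix a smooth non-increasing function $f$ on $[0,\infty)$ with $f'<0$ on $[0,1/4]$, $f=0$ on $[1,\infty)$ and $\int_{\R^n}f(|x|^2)\,dx=1$. Define
\[
\theta_V(X,r)=r^{-n}\int f\big(|Y-X|^2/r^2\big)\,d\|V\|(Y).
\]
Then $\theta_V(X,r)\to\Theta(V,X)$ as $r\to0$, and $\theta_{\bC}(0,r)=\Theta_0$ for all $r$. For a $k$-dimensional subspace $L$ with orthonormal basis $e_1,\dots,e_k$, define
\[
\delta_L(V)^2=\int_{\B_2}\Big(|Y^\perp|^2+\sum_{j=1}^k|e_j^\perp|^2\Big)\,d\|V\|(Y).
\]

\subsection{Statement of the main estimate}

\begin{theorem}\label{loj}
Assume Hypothesis $(\star)$. There are $\eps_0\in(0,1)$ and $C<\infty$, depending only on $\bC$ and $\cV$, such that if $(V,\kappa)\in\cV$, $\kappa\le\eps_0$ and $\dd(V,\bC)\le\eps_0$, then for every $k$-dimensional subspace $L$,
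\begin{equation}\label{loj-eq}
|\theta_V(0,1)-\Theta_0|^\beta\le C\big(\delta_L(V)^2+\kappa\big).
\end{equation}
\end{theorem}

No assumption is made on $V$ near the spine, where it may be singular or have complicated topology. We first move the mass defining $\theta_V(0,1)$ to a region away from the spine, and then estimate it slice by slice.

In the next two subsections $L=L_0=\{0\}\times\R^k$ and $\delta=\delta_{L_0}(V)$. Points are written $Y=(x,y)\in\R^{D-k}\times\R^k$, and $\rho=|x|$. Note that on $\B_2$,
\begin{equation}\label{xperp}
|(x,0)^\perp|^2\le C\Big(|Y^\perp|^2+\sum_j|e_j^\perp|^2\Big).
\end{equation}

\subsection{Moving the mass away from the spine}

Fix a non-negative $\chi_0\in C^\infty_c((1/2,1))$ with $\int\chi_0(t)\,t^{d-1}dt=1$, and put
\[
\chi(\rho,y)=\chi_0(\rho)\int_0^\infty f(t^2+|y|^2)\,t^{d-1}\,dt .
\]
This function is smooth and is supported in $A'=\{1/2\le\rho\le1,\ |y|\le1\}$. Computing $\theta_{\bC}(0,1)$ in polar coordinates gives
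\begin{equation}\label{theta0}
\Theta_0=q\,|\Sigma|\iint\chi(\rho,y)\,\rho^{d-1}\,d\rho\,dy .
\end{equation}

\begin{lemma}\label{move}
For every pair $(V,\kappa)$,
\[
\Big|\theta_V(0,1)-\int\chi\,d\|V\|\Big|\le C\big(\delta^2+\kappa\|V\|(\B_2)\big).
\]
\end{lemma}

\begin{proof}
Let
\[
\psi(\rho,y)=\rho^{-d}\int_0^\rho\big(f(t^2+|y|^2)-\chi(t,y)\big)\,t^{d-1}\,dt .
\]
By the definition of $\chi$, this vanishes if $\rho\ge1$ or $|y|\ge1$. For $\rho<1/2$ it equals $\int_0^1f(t^2\rho^2+|y|^2)\,t^{d-1}dt$. Hence $\psi\in C^\infty_c(\B_2)$ and $\psi_\rho/\rho$ is bounded. Moreover $d\cdot\psi+\rho\psi_\rho=f(|Y|^2)-\chi$.

Take $\xi=\psi\cdot(x,0)$. The tangential divergence of $(x,0)$ is $d+\sum_j|e_j^\perp|^2$, so
\[
\dv_V\xi=f(|Y|^2)-\chi+\psi\sum_j|e_j^\perp|^2-(\nabla\psi)^\perp\cdot(x,0)^\perp .
\]
Since $\nabla\psi=(\psi_\rho/\rho)(x,0)+\sum_j\psi_{y_j}e_j$, the last two terms are bounded by a constant times the right-hand side of \eqref{xperp}. The lemma now follows from \eqref{fv}.
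\end{proof}

\subsection{The area of the slices}

Let $A=\{1/4<\rho<5/4,\ |y|<5/4\}\subset\B_2$. For $\omega\in\Sigma$, let $N_\omega$ be the normal space of $C\times L_0$ at $\omega$. By a \emph{sheet} we mean the image in $A$ of a map
\begin{equation}\label{sheet}
F(\omega,\rho,y)=\Big(\rho\,\frac{\omega+u}{|\omega+u|},\,y\Big),\qquad u=u(\omega,\rho,y)\in N_\omega,
\end{equation}
with $u$ smooth. For fixed $(\rho,y)$, the points $(\omega+u)/|\omega+u|$ form a submanifold $\Sigma_{\rho,y}$ of the unit sphere, which we call a \emph{slice}.

\begin{lemma}\label{slice}
There are $\sigma>0$ and $C<\infty$, depending only on $\bC$, with the following property. Suppose $(V,\kappa)$ is a pair with $\delta,\kappa\le1$ such that in $A$ the varifold $V$ is the sum of $q$ sheets, each satisfying $\|u\|_{C^{2,1/2}}\le\sigma$. Then
\[
\Big|\int\chi\,d\|V\|-\Theta_0\Big|\le C(\delta+\kappa)^{2/\beta}.
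\]
\end{lemma}

\begin{proof}
Consider one sheet $M$, given by \eqref{sheet}. Put
\[
v_0=\rho\,\partial_\rho u+y\cdot\partial_yu,\qquad v_j=\partial_{y_j}u\quad(1\le j\le k).
\]
The vectors $(\rho\partial_\rho+y\cdot\partial_y)F$ and $\partial_{y_j}F$ are tangent to $M$. They differ from $F$ and $e_j$, respectively, by the images of $v_0$ and $v_j$ under the derivative of \eqref{sheet} with respect to $u$. For small $\sigma$ this derivative maps $N_\omega$ injectively onto a subspace uniformly transverse to $M$. Hence $|v_0|\le C|F^\perp|$ and $|v_j|\le C|e_j^\perp|$, so
\begin{equation}\label{L2}
\|v_j\|_{L^2(A)}\le C\delta\qquad(0\le j\le k).
\end{equation}

Let $\mathcal M(u)$ be $\rho$ times the projection onto $N_\omega$ of the mean curvature vector of $M$. For small $\sigma$, the operator $\mathcal M$ is a quasilinear, strongly elliptic second-order system, and $|\mathcal M(u)|$ is comparable to the length of the mean curvature vector. It commutes with translations in $y$ and with the dilations $(\rho,y)\mapsto(t\rho,ty)$. Since the mean curvature of $M$ is $h(Y,T_YM)$ and $u$ is bounded in $C^2$, we have $\|\mathcal M(u)\|_{C^1}\le C\kappa$. Differentiating along the translations and dilations gives
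\[
|D\mathcal M(u)\,v_j|\le C\kappa\qquad(0\le j\le k).
\]
The linear operator $D\mathcal M(u)$ has uniformly H\"older continuous coefficients. The interior $W^{2,p}$ estimates and \eqref{L2} therefore yield $\|v_j\|_{C^1(A')}\le C(\delta+\kappa)$. Thus every derivative of $u$ of order one or two that involves $\rho$ or $y$ is bounded by $C(\delta+\kappa)$ on $A'$.

Fix $(\rho_0,y_0)$ with $1/2\le\rho_0\le1$ and $|y_0|\le1$, and let $\tilde u(\omega,\rho,y)=u(\omega,\rho_0,y_0)$. At each point $(\omega,\rho_0,y_0)$ the $2$-jets of $u$ and $\tilde u$ differ by at most $C(\delta+\kappa)$. So $|\mathcal M(\tilde u)|\le C(\delta+\kappa)$ at these points. The sheet defined by $\tilde u$ is the product of $\R^k$ with the cone over $\Sigma_{\rho_0,y_0}$, whose mean curvature is $\rho^{-1}$ times that of $\Sigma_{\rho_0,y_0}$ in the sphere. By \eqref{LS},
\begin{equation}\label{area}
\big||\Sigma_{\rho_0,y_0}|-|\Sigma|\big|\le C(\delta+\kappa)^{2/\beta}.
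\end{equation}

Finally, let $J$ be the Jacobian of the map $(\rho,y):M\to\R^{k+1}$. The vectors $\nabla\rho,e_1,\dots,e_k$ are orthonormal, so the Gram matrix of their tangential parts is the identity minus the Gram matrix of their normal parts. Hence $0\le1-J\le C\big(|(x,0)^\perp|^2+\sum_j|e_j^\perp|^2\big)$ on $M$. By \eqref{xperp} and the coarea formula,
\[
\Big|\int_M\chi\,d\cH^n-\iint\chi(\rho,y)\,\rho^{d-1}\,|\Sigma_{\rho,y}|\,d\rho\,dy\Big|\le C\delta^2 .
\]
Sum over the $q$ sheets and use \eqref{area}, \eqref{theta0} and $\delta^2\le\delta^{2/\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loj}]
If the theorem is false, there are $(V_i,\kappa_i)\in\cV$ and subspaces $L_i$ with $\kappa_i\to0$, $\dd(V_i,\bC)\to0$ and
\begin{equation}\label{contra}
|\theta_{V_i}(0,1)-\Theta_0|^\beta>i\,\big(\delta_{L_i}(V_i)^2+\kappa_i\big).
\end{equation}
The left-hand side tends to zero, so $\delta_i:=\delta_{L_i}(V_i)\to0$. After passing to a subsequence, $L_i\to L_\infty$. By varifold convergence, every vector of $L_\infty$ is tangent to $\bC$ almost everywhere. Hence $L_\infty\subset S(\bC)=L_0$, and so $L_\infty=L_0$.

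Apply rotations tending to the identity which take $L_i$ to $L_0$. They change neither side of \eqref{contra}. By Hypothesis $(\star)$ and the implicit function theorem, for large $i$ the rotated $V_i$ is the sum in $A$ of $q$ sheets with $\|u\|_{C^{2,1/2}}\le\sigma$. Lemmas~\ref{move} and~\ref{slice} give
\[
|\theta_{V_i}(0,1)-\Theta_0|\le C(\delta_i+\kappa_i)^{2/\beta}+C\kappa_i\le C(\delta_i^2+\kappa_i)^{1/\beta},
\]
with $C$ independent of $i$. This contradicts \eqref{contra}.
\end{proof}

\section{Decay of the density excess away from a set of small content}\label{decay}

\subsection{Statement of the local theorem}

For a set $E$, let $\cH^s_\infty(E)$ be the infimum of $\sum_j\rho_j^{\,s}$ over all countable covers of $E$ by balls of radii $\rho_j$.

\begin{theorem}\label{local}
Assume Hypothesis $(\star)$, and let $s\in(k-1,k]$ and $\eta>0$. There are $\eps>0$ and $C<\infty$ such that, if $(V,\kappa)\in\cV$, $\kappa\le\eps$ and $\dd(V,\bC)\le\eps$, then
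\[
E:=\{X\in\B_1:\Theta(V,X)\ge\Theta_0\}=G\cup Z,
\]
where $\cH^s_\infty(Z)<\eta$, and at each $X\in G$ there is a unique tangent cone $\bC_X$. Moreover $\Theta(V,X)=\Theta_0$ and
\[
\dd(V_{X,r},\bC_X)\le C|\log r|^{-\lambda/(1-2\lambda)}\qquad\text{for }X\in G,\ 0<r\le1/2 .
\]
\end{theorem}

Throughout this section we assume Hypothesis $(\star)$ and fix $(V,\kappa)\in\cV$ with $\kappa\le\eps_0$ and $\dd(V,\bC)\le1$. We abbreviate $\theta_V$ to $\theta$.

\subsection{Consequences of the monotonicity formula}

Let $X\in\B_1$ and $0<r\le1$. Using \eqref{fv} with $\xi=f(|Y-X|^2/r^2)(Y-X)$ gives
\[
r\,\partial_r\theta(X,r)=2r^{-n-2}\int|f'|\,|(Y-X)^\perp|^2\,d\|V\|+r^{-n}\int f\,H\cdot(Y-X)\,d\|V\|,
\]
where $f$ and $f'$ are evaluated at $|Y-X|^2/r^2$. The last term is at most $\kappa r\,\theta(X,r)$ in absolute value. Hence $e^{\kappa r}\theta(X,r)$ is non-decreasing, and $\theta(X,r)\le\Lambda$ for a constant $\Lambda=\Lambda(\bC)$. Define the \emph{density excess} and its drop by
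\[
\Phi(X,r)=\theta(X,r)+(\Lambda+1)\kappa r-\Theta_0,\qquad W(X,r)=\Phi(X,16r)-\Phi(X,r),
\]
the latter for $r\le1/16$. Then $\Phi(X,\cdot)$ is non-decreasing and tends to $\Theta(V,X)-\Theta_0$ as $r\to0$. In particular $\Phi(X,\cdot)\ge0$ for $X\in E$. Integrating the formula above over the radii in $[8r,16r]$ gives
\begin{equation}\label{W}
\kappa r+r^{-n-2}\int_{\B_{4r}(X)}|(Y-X)^\perp|^2\,d\|V\|(Y)\le C\,W(X,r).
\end{equation}

\begin{lemma}\label{drift}
If $X\in\B_1$, $0<r'<r\le1/16$ and $\Phi(X,16r)-\Phi(X,r')\le1$, then
\[
\dd(V_{X,r},V_{X,r'})\le C\log(r/r')\,\big(\Phi(X,16r)-\Phi(X,r')\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\varphi\in C^1_c(\B_3)$ with $|\nabla\varphi|\le1$, and let $t\in[r',r]$. Apply \eqref{fv} to $V_{X,t}$, whose mean curvature $H_t$ is at most $\kappa t$, with $\xi=\varphi\,Y$. This gives
\[
-t\frac{d}{dt}\int\varphi\,d\|V_{X,t}\|=\int(n\varphi+Y\cdot\nabla\varphi)\,d\|V_{X,t}\|=\int(Y^\perp\cdot\nabla\varphi-\varphi\,Y\cdot H_t)\,d\|V_{X,t}\| .
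\]
Since $\|V_{X,t}\|(\B_3)\le C\Lambda$, the Cauchy--Schwarz inequality and \eqref{W} bound the right-hand side by $C\,W(X,t)^{1/2}$. Now use $W(X,t)\le\Phi(X,16r)-\Phi(X,r')$ and integrate in $\log t$.
\end{proof}

\subsection{The points at which the excess does not drop}

\begin{lemma}\label{tube}
For each $\tau\in(0,1)$ there is $c=c(\tau,\bC,\cV)\in(0,1/2)$ with the following property. Let $0<r\le1/16$ and $0<b\le1$. Let $F\subset\B_1$ be contained in a ball of radius $r$, and suppose that every $X\in F$ satisfies
\[
\dd(V_{X,r},\bC)\le\eps_0\qquad\text{and}\qquad b-c\,b^\beta<\Phi(X,r)\le\Phi(X,16r)\le b .
\]
Then $F$ lies in the $\tau r$-neighbourhood of an affine plane of dimension $k-1$.
\end{lemma}

\begin{proof}
If not, we can choose $X_0,\dots,X_k\in F$ successively so that each $X_i$ with $i\ge1$ has distance at least $\tau r$ from the affine span of $X_0,\dots,X_{i-1}$. Let $L$ be the span of the vectors $X_i-X_0$. Every unit vector in $L$ is a linear combination of the vectors $(X_i-X_0)/r$ with coefficients bounded by $C(\tau)$. Also
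\[
(X_i-X_0)^\perp=(Y-X_0)^\perp-(Y-X_i)^\perp\qquad\text{and}\qquad\B_{2r}(X_0)\subset\B_{4r}(X_i).
\]
By \eqref{W} and the hypothesis,
\[
\delta_L(V_{X_0,r})^2+\kappa r\le C(\tau)\sum_{i=0}^kW(X_i,r)\le C(\tau)\,c\,b^\beta .
\]
On the other hand, $\Phi(X_0,r)>b/2$. Apply Theorem~\ref{loj} to the pair $(V_{X_0,r},\kappa r)$, and note that $(\kappa r)^\beta\le\kappa r$. We obtain
\[
(b/2)^\beta<\Phi(X_0,r)^\beta\le C\big(\delta_L(V_{X_0,r})^2+\kappa r\big)\le C(\tau)\,c\,b^\beta .
\]
This is impossible if $c$ is small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{local}}

\noindent\textbf{Step 1:} \emph{Choice of parameters.} There is $C_0=C_0(D)\ge1$ such that, for every $\tau\in(0,1)$, a ball of radius $r$ is covered by $C_0\tau^{-D}$ balls of radius $\tau r$, and its intersection with the $\tau r$-neighbourhood of a $(k-1)$-plane is covered by $C_0\tau^{1-k}$ such balls. Put
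\[
\gamma=\frac{s-k+1}{4},\qquad\nu=\frac\gamma D,
\]
and fix $\tau\le1/16$ with $2C_0\le\tau^{-\gamma}$. Let $c$ be given by Lemma~\ref{tube}, and define thresholds by
\[
b_0=1,\qquad b_{l+1}=b_l-c\,b_l^\beta .
\]
Since $(1-t)^{1-\beta}\ge1+(\beta-1)t$ for $0\le t<1$, we have $b_{l+1}^{1-\beta}\ge b_l^{1-\beta}+(\beta-1)c$. Hence
\begin{equation}\label{bl}
b_l\le C(1+l)^{-p},\qquad p=\frac1{\beta-1}>1 .
\end{equation}
For $j\ge0$ and $X\in E$, put $r_j=\tau^{j+1}$ and $\Phi_j(X)=\Phi(X,16r_j)$. The sequence $\Phi_j(X)$ is non-negative and non-increasing.

Let $\eps'\in(0,1)$, to be chosen later. None of the constants below depends on $\eps'$. If $\eps$ is small enough, depending on $\eps'$, then
\begin{equation}\label{start}
\Phi_0(X)\le\eps'\quad\text{and}\quad\dd(V_{X,r_0},\bC)\le\eps_0/2\qquad\text{for all }X\in E .
\end{equation}
Indeed, along a sequence with $\eps\to0$, any limit of points of $E$ has density at least $\Theta_0$ in $\bC$. It therefore lies in $L_0$, and $\bC$ is a cone about that point.

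\medskip
\noindent\textbf{Step 2:} \emph{Levels.} For $X\in E$, set $l_0(X)=0$ and
\[
l_{j+1}(X)=\begin{cases}l_j(X)+1&\text{if }\Phi_{j+1}(X)\le b_{l_j(X)+1},\\ l_j(X)&\text{otherwise.}\end{cases}
\]
By induction, $\Phi_j(X)\le b_{l_j(X)}$ for all $j$. Let $G$ be the set of $X\in E$ with $l_j(X)\ge\nu j$ for every $j$. For $J\ge1$, let $Z_J$ be the set of $X\in E$ for which this inequality first fails at $j=J$. Then $Z:=E\setminus G$ is the union of the sets $Z_J$.

If $\eps'\le b_{J_0}$, then $l_j(X)=j$ for all $j\le J_0$. So $Z_J$ is empty for $J\le J_0$, where $J_0\to\infty$ as $\eps'\to0$.

\medskip
\noindent\textbf{Step 3:} \emph{The rescalings remain close to $\bC$.} Since $16r_{j+2}\le r_{j+1}$, Lemma~\ref{drift} gives
\[
\dd(V_{X,r},V_{X,r_j})\le C\big(\Phi_j(X)-\Phi_{j+2}(X)\big)^{1/2}\qquad\text{for }r_{j+1}\le r\le r_j .
\]
By the Cauchy--Schwarz inequality and $\Phi_j\ge0$, for every $I\ge1$,
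\begin{equation}\label{block}
\sum_{j=I}^{2I-1}\big(\Phi_j(X)-\Phi_{j+2}(X)\big)^{1/2}\le\big(2I\,\Phi_I(X)\big)^{1/2}.
\end{equation}
Let $X\in Z_J$. For $j\le J-1$ we have $l_j(X)\ge\nu j$, so \eqref{bl} and \eqref{start} give $\Phi_j(X)\le\min\{\eps',C(1+j)^{-p}\}$. Summing \eqref{block} over $I=2^i\le J-1$, we find that for all $j\le J$,
\[
\dd(V_{X,r_j},V_{X,r_0})\le C\sqrt{\eps'}+C\sum_{i=0}^\infty\big(2^i\min\{\eps',2^{-ip}\}\big)^{1/2}.
\]
Because $p>1$, the right-hand side tends to zero as $\eps'\to0$. For small $\eps'$, independent of $J$, we conclude from \eqref{start} that
\begin{equation}\label{trap}
\dd(V_{X,r_j},\bC)\le\eps_0\qquad\text{for }X\in Z_J\text{ and }0\le j\le J .
\end{equation}

\medskip
\noindent\textbf{Step 4:} \emph{Covering $Z$.} Fix $J$. The sequence $(l_0(X),\dots,l_J(X))$ takes at most $2^J$ values on $Z_J$. Let $F\subset Z_J$ be the set on which it takes a given value $(l_0,\dots,l_J)$. We cover $F$ by balls of radius $r_j$, successively for $j=0,\dots,J$, starting with $C_0\tau^{-D}$ balls of radius $r_0$. Let $B$ be one of the balls of radius $r_j$, where $j<J$.

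If $l_{j+1}=l_j+1$, we cover $B$ by $C_0\tau^{-D}$ balls of radius $r_{j+1}$. This case occurs for fewer than $\nu J$ values of $j$.

If $l_{j+1}=l_j=l$, then every $X\in F\cap B$ satisfies
\[
b_l-c\,b_l^\beta<\Phi_{j+1}(X)\le\Phi(X,r_j)\le\Phi(X,16r_j)\le b_l .
\]
By \eqref{trap} and Lemma~\ref{tube}, $F\cap B$ is covered by $C_0\tau^{1-k}$ balls of radius $r_{j+1}$.

Thus the number of balls of radius $r_J$ needed to cover $Z_J$ is at most
\[
C_0\tau^{-D}\,(2C_0)^J\,\tau^{-(k-1)J}\,\tau^{-D\nu J}\le C_0\tau^{-D}\,\tau^{-(s-2\gamma)J}.
\]
It follows that
\[
\cH^s_\infty(Z)\le C_0\tau^{-D}\sum_{J>J_0}\tau^{2\gamma J},
\]
which is less than $\eta$ if $\eps'$ is small. This fixes $\eps'$, and hence $\eps$.

\medskip
\noindent\textbf{Step 5:} \emph{Convergence on $G$.} For $X\in G$ we have $\Phi_j(X)\le C(1+j)^{-p}$ for all $j$. In particular $\Theta(V,X)=\Theta_0$. Summing \eqref{block} over $I=2^iJ$, $i\ge0$, gives
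\[
\dd(V_{X,r},V_{X,r'})\le C\,J^{-(p-1)/2}\qquad\text{whenever }J\ge1\text{ and }0<r,r'\le r_J .
\]
So all tangent cones at $X$ agree in $\B_3$, and hence coincide. The stated rate follows because $(p-1)/2=\lambda/(1-2\lambda)$ and $|\log r_J|=(J+1)|\log\tau|$. \qed

\medskip
Theorem~\ref{main3} is the case of Theorem~\ref{local} in which $q=1$ and $\cV$ is the class of stationary varifolds.

\begin{remark}
If \eqref{LS} holds with $\lambda=1/2$, as it does when $\Sigma$ is integrable, the same proof works with $\beta=1$ and $b_l=(1-c)^l$. The convergence on $G$ then takes place at a rate $r^\alpha$, where $\alpha>0$ depends on $s$, $\bC$ and $\cV$.
\end{remark}

\section{Uniqueness of tangent cones and the structure of the singular set}\label{unique}

Let $V$ be a stationary integral $n$-varifold in a smooth Riemannian manifold. Call a regular $k$-cylinder \emph{admissible} if it has multiplicity one, or if $V$ is a stable hypersurface. By Lemma~\ref{hyp}, an admissible cylinder and the class of $V$ satisfy Hypothesis $(\star)$.

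\begin{theorem}\label{global}
Let $V$ be as above and let $1\le k\le n-1$.
\begin{itemize}
\item[(a)] Let $E_k$ be the set of points of $\spt\|V\|$ at which every tangent cone with spine of dimension at least $k$ is an admissible regular $k$-cylinder. There is a set $\mathcal Z\subset E_k$ with $\dim_{\cH}\mathcal Z\le k-1$ such that, at every point of $E_k\setminus\mathcal Z$, the varifold $V$ converges logarithmically to a regular $k$-cylinder. Moreover, $E_k\setminus\mathcal Z$ is contained in a countable union of $k$-dimensional $C^1$ submanifolds.
\item[(b)] $V$ converges logarithmically at $\cH^k$-a.e.\ point of $\mathcal S^k$ at which some tangent cone is an admissible regular $k$-cylinder.
\end{itemize}
\end{theorem}

\begin{proof}
The statements are local, so we may work in one ball $U$ as in the definition of the class of $V$. We first note that the set $\mathcal D$ of densities of regular cylinders is countable. Indeed, by \eqref{LS}, area is locally constant on the space of compact smooth minimal submanifolds of a sphere, and this space is separable in the smooth topology.

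Let $\mathcal N$ be the set of points of $\spt\|V\|$ at which $V$ does not converge logarithmically. Theorem~\ref{local} has the following consequence.

\smallskip
\noindent\emph{Claim. Suppose $r_i\to0$ and $V_{X_0,r_i}\to\bC$, where $\bC$ is an admissible regular $k$-cylinder. Then for every $s\in(k-1,k]$,}
\begin{equation}\label{claim}
r_i^{-s}\,\cH^s_\infty\big(\{X\in\mathcal N\cap\B_{r_i}(X_0):\Theta(V,X)=\Theta(V,X_0)\}\big)\to0 .
\end{equation}
Indeed, given $\eta>0$, Theorem~\ref{local} applies to $V_{X_0,r_i}$ for all large $i$. After rescaling, the set in \eqref{claim} lies in $E\setminus G=Z$.

\smallskip
\noindent\emph{Proof of the dimension bound in} (a). Put $\mathcal Z=E_k\cap(\mathcal N\cup\mathcal S^{k-1})$. At each point of $E_k\setminus\mathcal Z$ the tangent cone is unique and has spine of dimension at least $k$, so it is a regular $k$-cylinder.

We have $\dim_{\cH}\mathcal S^{k-1}\le k-1$, and the density at each point of $E_k\setminus\mathcal S^{k-1}$ belongs to $\mathcal D$. If $\dim_{\cH}\mathcal Z>k-1$, there are therefore $s\in(k-1,k]$ and $\Theta_0\in\mathcal D$ such that
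\[
\mathcal Z'=\{X\in E_k\cap\mathcal N:\Theta(V,X)=\Theta_0\}
\]
has $\cH^s(\mathcal Z')>0$. By the upper density theorem for $\cH^s_\infty$ (\cite[2.10.19]{Fed69}), there are $X_0\in\mathcal Z'$ and $r_i\to0$ with
\begin{equation}\label{dens}
\cH^s_\infty\big(\mathcal Z'\cap\B_{r_i}(X_0)\big)\ge c\,r_i^{\,s},\qquad c=c(s)>0 .
\end{equation}
Pass to a subsequence so that $V_{X_0,r_i}$ converges to a cone $\bC$, whose density is $\Theta_0$. By upper semicontinuity of density, for large $i$ the rescaled sets $r_i^{-1}(\mathcal Z'-X_0)\cap\B_1$ lie in any given neighbourhood of $S(\bC)\cap\overline{\B}_1$. Since $s>k-1$, \eqref{dens} forces $\dim S(\bC)\ge k$. As $X_0\in E_k$, the cone $\bC$ is an admissible regular $k$-cylinder. Now \eqref{dens} contradicts \eqref{claim}.

\smallskip
\noindent\emph{Proof of the covering statement in} (a). Fix a compact set $K\subset U$, a density $\Theta_0\in\mathcal D$ and a large integer $m$. Let $F$ be the set of $X\in K$ for which there is a stationary integral cone $\bC_X$ of density $\Theta_0$, with $\dim S(\bC_X)\ge k$, such that
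\[
\dd(V_{X,r},\bC_X)\le|\log r|^{-1/m}\qquad\text{for all }0<r\le1/m .
\]
Countably many sets of this kind cover $E_k\setminus\mathcal Z$. For fixed $r$, the map $X\mapsto V_{X,r}$ is continuous with respect to $\dd$. By the uniformity of the estimate and the compactness of stationary integral cones of fixed density, $F$ is compact and $X\mapsto\bC_X$ is continuous on $F$.

Let $X_0\in F$ satisfy $\dim S(\bC_{X_0})=k$. A limit of spines is contained in the spine of the limit cone. Hence, for $X\in F$ near $X_0$, the subspace $L_X=S(\bC_X)$ has dimension exactly $k$ and depends continuously on $X$.

Suppose that $X_i\ne X_i'$ are points of $F$, both converging to such a point $X$, and let $t_i=|X_i'-X_i|$. Then $V_{X_i,t_i}\to\bC_X$. Every limit point of $(X_i'-X_i)/t_i$ has density at least $\Theta_0$ in $\bC_X$, and so lies in $L_X$.

It follows that near $X_0$ the set $F$ is the graph of a function $g$ over a compact subset of $L_{X_0}$. The planes $L_X$ are the graphs of linear maps $A(x)$ depending continuously on $x$, and
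\[
|g(x')-g(x)-A(x)(x'-x)|=o(|x'-x|)
\]
uniformly. By Whitney's extension theorem, $F$ is contained near $X_0$ in a $k$-dimensional $C^1$ submanifold. Countably many such neighbourhoods cover $F\cap(E_k\setminus\mathcal Z)$.

\smallskip
\noindent\emph{Proof of} (b). By \cite{NV}, $\mathcal S^k$ is countably $k$-rectifiable. If (b) fails, there are therefore $\Theta_0\in\mathcal D$, a $k$-dimensional $C^1$ submanifold $\Gamma$, and a set $\mathcal Z'\subset\Gamma\cap\mathcal N$ of positive $\cH^k$ outer measure, such that every point of $\mathcal Z'$ has density $\Theta_0$ and has an admissible regular $k$-cylinder as a tangent cone.

Let $X_0\in\mathcal Z'$ be a point at which $\mathcal Z'$ has outer density one in $\Gamma$. Projecting onto the tangent plane of $\Gamma$ shows that
\[
\cH^k_\infty\big(\mathcal Z'\cap\B_r(X_0)\big)\ge r^k/2\qquad\text{for all small }r>0 .
\]
Choose $r_i\to0$ so that $V_{X_0,r_i}$ converges to an admissible regular $k$-cylinder. This contradicts \eqref{claim} with $s=k$.
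\end{proof}

\begin{corollary}\label{cor-hyp}
If $V$ is a stable hypersurface of dimension $n\ge8$, then $\sing V\subset E_{n-7}$. Consequently Theorem~\ref{main1} holds.
\end{corollary}

\begin{proof}
Let $\bC$ be a tangent cone at a singular point. By the regularity and compactness theorems of \cite{SS} and \cite{Wic}, $\bC$ is not supported on a hyperplane, and it is a smooth embedded hypersurface outside a set $\sing\bC$ of dimension at most $n-7$. Since $S(\bC)\subset\sing\bC$, we have $\dim S(\bC)\le n-7$.

Suppose equality holds, and write $\spt\|\bC\|=C\times S(\bC)$. A singular point of $C$ other than the origin would produce a subset of $\sing\bC$ of dimension $n-6$. So the link of $C$ is a compact embedded minimal hypersurface of $\mathbb S^7$. It is connected by \cite{Fra}, so $\bC$ has constant multiplicity. Thus $\bC$ is an admissible regular $(n-7)$-cylinder. Now apply Theorem~\ref{global}(a) with $k=n-7$.
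\end{proof}

Finally, the same argument applies in any codimension when higher multiplicity cannot occur.

\begin{corollary}\label{cor-mult}
Let $V$ be a stationary integral varifold, and let $\mathcal T$ be the collection of cones obtained from $V$ by taking tangent cones one or more times. Suppose that every cone in $\mathcal T$ has multiplicity one almost everywhere, and that every non-planar cone in $\mathcal T$ has spine of dimension at most $k$, where $1\le k\le n-1$. Then $V$ has a unique tangent cone at every point outside a set of Hausdorff dimension at most $k-1$.
\end{corollary}

\begin{proof}
By Allard's theorem, no tangent cone at a singular point is planar. Let $\bC$ be a tangent cone at a singular point with $\dim S(\bC)=k$. At a point of $\spt\|\bC\|\setminus S(\bC)$, every tangent cone to $\bC$ has spine of dimension at least $k+1$, so it is a plane of multiplicity one. By Allard's theorem again, $\bC$ is a regular $k$-cylinder of multiplicity one. Hence $\sing V\subset E_k$, and Theorem~\ref{global}(a) applies.
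\end{proof}

For example, let $V$ be the stationary graph of a Lipschitz map of $n\ge5$ variables, in any codimension. Its iterated tangent cones are multiplicity one Lipschitz graphs. By \cite{Bar} and \cite{FC}, the non-planar ones have spine of dimension at most $n-4$. So the tangent cones of $V$ are unique outside a set of dimension at most $n-5$.

\begin{thebibliography}{Sim95}
\bibitem[AS]{AS} D. Adams and L. Simon, \emph{Rates of asymptotic convergence near isolated singularities of geometric extrema}, Indiana Univ. Math. J. 37 (1988).
\bibitem[All]{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).
\bibitem[Alm]{Alm} F. J. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.
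\bibitem[Bar]{Bar} J. L. M. Barbosa, \emph{An extrinsic rigidity theorem for minimal immersions from $S^2$ into $S^n$}, J. Differential Geom. 14 (1979).
\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).
\bibitem[DMS]{DMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III}, arXiv:2304.11553.
\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem[Fed70]{Fed70} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. 76 (1970).
\bibitem[FTW]{FTW} B. Firester, R. Tsiamis and Y. Wang, \emph{Uniqueness of cylindrical tangent cones $C_{p,q}\times\R$}, preprint, 2025.
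\bibitem[FC]{FC} D. Fischer-Colbrie, \emph{Some rigidity theorems for minimal submanifolds of the sphere}, Acta Math. 145 (1980).
\bibitem[Fra]{Fra} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).
\bibitem[HS]{HS} A. Halavati and L. Spolaor, \emph{On cylindrical singularities of minimal hypersurfaces}, arXiv:2610.10754.
\bibitem[KW]{KW} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents, Part II}, arXiv:2304.10272.
\bibitem[Li]{Li} Y. Li, \emph{Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.
\bibitem[NV]{NV} A. Naber and D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020).
\bibitem[SS]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).
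\bibitem[Sim83]{Sim83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem[Sim]{SimGMT} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem[Sim93]{Sim93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
\bibitem[Sim94]{Sim94} L. Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).
\bibitem[Sim95]{Sim95} L. Simon, \emph{Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps}, Surveys in Differential Geometry II, 1995.
\bibitem[Sim23]{Sim23} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023).
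\bibitem[Sze]{Sze} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem[Whi]{Whi} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).
\bibitem[Wic]{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).
\end{thebibliography}

\end{document}
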